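# Semisimple Hopf subalgebras of prime index and Hopf algebras of dimension $pq$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a finite dimensional Hopf algebra over an algebraically closed field of characteristic 0, and let $A$ be a semisimple Hopf subalgebra of prime index. We prove that either $H$ is semisimple, or $A$ is the coradical of $H$ and the associated braided Hopf algebra is a quantum line. We deduce the conjecture that every Hopf algebra of dimension $pq$, for distinct primes $p$ and $q$, is a group algebra or the dual of one. We also show that a braided Hopf algebra of prime dimension over an arbitrary semisimple Hopf algebra is a quantum line, unless its bosonization is semisimple.

## §1. Introduction

All Hopf algebras below have finite dimension over an algebraically closed field $\Bbbk$ of characteristic 0. We begin with the way in which Andruskiewitsch and Schneider study pointed Hopf algebras in [AS]. If the coradical $H_0$ of $H$ is a Hopf subalgebra, then $\operatorname{gr}H\simeq R\#H_0$, where $R$ is a graded braided Hopf algebra in ${}^{H_0}_{H_0}\mathcal{YD}$, called the *diagram* of $H$. The primitive elements of $R$ generate a Nichols algebra, whose dimension is dictated by its braiding and divides $\dim R=[H:H_0]$. Arithmetic restrictions on the index thus become restrictions on the braiding. The smallest possibility for $R$ is the following.

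**Definition.** A *quantum line* of dimension $n>1$ over a Hopf algebra $A$ is a braided Hopf algebra $\Bbbk[y]/(y^n)$ in ${}^A_A\mathcal{YD}$, where $y$ is primitive and spans a Yetter–Drinfeld submodule, with
$$\delta(y)=g\otimes y,\qquad g\cdot y=\xi y,\qquad \operatorname{ord}\xi=n. \tag{1.1}$$

Here $g$ is group-like and its order is a multiple of $n$, so $n$ divides $\dim A$. By [AS, Proposition 7.5], a pointed Hopf algebra whose coradical has prime index has a quantum line as its diagram. In particular, a pointed Hopf algebra of dimension $pq$, with $p\neq q$ primes, is a group algebra.

The problem we address lies outside the scope of [AS], since it assumes nothing about the coradical.

**Conjecture.** *If $p$ and $q$ are distinct primes, every Hopf algebra of dimension $pq$ is semisimple.*

This is the natural next case after Zhu's theorem on prime dimension [Z] and Ng's theorem on dimension $p^2$ [Ng1]. Semisimple Hopf algebras of dimension $pq$ are group algebras or their duals [Ma], [GW], [EG1]. The conjecture was checked in several small dimensions in [AN] and [BD]. It was then proved for twin primes [Ng2], for $p<q\le 2p+1$ [EG3], for $p=2$ [Ng3], and for $p<q\le 4p+11$ [Ng4]. As far as we know, these are the best previous results. They leave infinitely many $q$ open for each odd $p$, starting with the dimensions 87 and 93; see [BG].

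Our main theorem says that a prime index by itself puts us in the situation of [AS].

**Theorem 1.1.** *Let $H$ be a Hopf algebra with a semisimple Hopf subalgebra $A$ of prime index $q$. Then exactly one of the following holds.*

1. *$H$ is semisimple.*
2. *$A$ is the coradical of $H$, and $\operatorname{gr}H\simeq R\#A$, where $R$ is a quantum line of dimension $q$.*

*In particular, $H$ is semisimple whenever $q$ does not divide $\dim A$.*

**Corollary 1.2.** *Let $p$ and $q$ be distinct primes. Every Hopf algebra of dimension $pq$ is semisimple, and hence is a group algebra or the dual of a group algebra.*

Theorem 1.1 also applies to bosonizations. Braided Hopf algebras of prime dimension were studied in [AS1]. In [AS, Proposition 7.5] they are assumed to have trivial coradical and to be defined over a group algebra. We remove the first assumption and weaken the second.

**Theorem 1.3.** *Let $A$ be a semisimple Hopf algebra, and let $R$ be a braided Hopf algebra of prime dimension in ${}^A_A\mathcal{YD}$. Then either $R\#A$ is semisimple or $R$ is a quantum line.*

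Let us explain the method. If $H_0$ is a Hopf subalgebra, the injective hull $I$ of the trivial comodule has the same dimension as the diagram. But $I$ exists for every $H$, so we use it as a provisional diagram. We attach to $I$ a square matrix with non-negative entries, indexed by the double cosets of $A$. A prime index forces this matrix to be scalar, which shows that $A$ is the coradical unless $H$ is semisimple. From there we follow [AS]: we pass to the Nichols algebra of the primitive elements and compare its dimension with the index. Since $A$ need not be a group algebra, a further argument is needed to see that this Nichols algebra has rank one.

Some ingredients have earlier models. The regular character and the Grothendieck ring of a non-semisimple Hopf algebra are studied in [Lo], and double cosets for semisimple Hopf algebras in [Bu]. The congruence in Lemma 4.1 is an analogue of Hanaki's theorem that the modular adjacency algebra of an association scheme of prime power order is local [Ha]; see also [HU].

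Section 2 deals with characters and double cosets, and Section 3 with connected braided Hopf algebras. Theorem 1.1 is proved in Section 4. Corollary 1.2 is proved in Section 5, and Theorem 1.3 in Section 6. A trace formula is recalled in the Appendix.

Our general reference is [Mo]. The antipode is denoted by $\mathcal S$ and the group of group-likes by $G(H)$. We use the following results freely.

- A Hopf algebra is free over each Hopf subalgebra [NZ].
- The conditions "semisimple", "cosemisimple", "$\mathcal S^2=\operatorname{id}$" and "$\operatorname{tr}\mathcal S^2\ne0$" are equivalent. When they hold, the character of the regular comodule is an integral [LR1], [LR2].
- The antipode has finite order, and $\mathcal S^4=\operatorname{id}$ if $G(H)$ and $G(H^*)$ are trivial [R1].

## §2. Characters and double cosets

By a comodule we mean a finite dimensional right $H$-comodule. The *character* $\chi_M\in H$ of a comodule $M$ is defined by $f(\chi_M)=\operatorname{tr}(f|_M)$ for $f\in H^*$. Characters are additive on exact sequences and multiplicative on tensor products, and $\varepsilon(\chi_M)=\dim M$. They span a subring $K\subset H$, which has the characters of the simple comodules as a $\mathbb Z$-basis. We write $K_{\mathbb Q}$ for their $\mathbb Q$-span.

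Let $I(W)$ be the injective hull of a simple comodule $W$. We recall that
$$M\otimes H\simeq H^{\oplus\dim M}\simeq H\otimes M, \tag{2.1}$$
$$H\simeq\bigoplus_W I(W)^{\oplus\dim W},\qquad \dim\operatorname{Hom}(M,I(W))=[M:W], \tag{2.2}$$
$$\operatorname{Hom}(X\otimes M,Y)\simeq\operatorname{Hom}(X,Y\otimes M^*). \tag{2.3}$$
By (2.3) and its mirror image, the tensor product of an injective comodule with any comodule, in either order, is injective.

For $h\in H$, let $L_h$ denote left multiplication by $h$ on $H$.

**Lemma 2.1.** *If $c\in K$, then $\operatorname{tr}L_c$ is an integer divisible by $\dim H$.*

*Proof.* Put $N=\dim H$, and let $\varphi\in H^*$ be the character of the regular module, so that $\varphi(h)=\operatorname{tr}L_h$. The module $H\otimes H$ is free of rank $N$, so $\varphi^2=N\varphi$. Thus $\varphi/N$ is an idempotent of $H^*$, and its trace on any comodule $M$ is an integer. That trace equals $\varphi(\chi_M)/N$. ∎

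For the rest of this section, $A$ is a semisimple Hopf subalgebra of arbitrary index $n$. Let
$$e=\frac{\chi_A}{\dim A}\in K_{\mathbb Q}.$$
This is the integral of $A$ with $\varepsilon(e)=1$. It is idempotent and $eA=\Bbbk e$. Since $H$ is free over $A$,
$$\dim eH=n. \tag{2.4}$$

For simple comodules $W$ and $W'$, write $W\to W'$ if $W'$ is a composition factor of $A\otimes W\otimes A$. Put $\mathcal E=eK_{\mathbb Q}e$. The *support* of an element of $K_{\mathbb Q}$ is the set of simple comodules whose characters occur in it.

**Lemma 2.2.** (i) *The relation $\to$ is an equivalence relation. Its classes $D_1,\dots,D_\theta$ may be numbered so that $D_1$ consists of the simple $A$-comodules.*

(ii) *$\mathcal E$ has a basis $u_1=e,u_2,\dots,u_\theta$, where $u_j$ has support $D_j$, has non-negative coefficients, and satisfies $\varepsilon(u_j)=1$.*

We call the $D_j$ the *double cosets* of $A$.

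*Proof.* The operator $\pi(c)=ece$ on $K_{\mathbb Q}$ is idempotent and has a non-negative matrix. It preserves $\varepsilon$, and it fixes $\chi_H$ by (2.1). We have $W\to W'$ exactly when $\chi_{W'}$ occurs in $\pi(\chi_W)$. The relation is reflexive because $\Bbbk\subset A$, and transitive because $\pi^2=\pi$.

To prove symmetry, fix $W$ and let $D=\{W':W\to W'\}$. Write $\chi_H=u+u'$, with $u$ supported in $D$ and $u'$ supported in the complement. Let $u''$ be the part of $\pi(u')$ supported in $D$. By transitivity $\pi(u)$ is supported in $D$, so $u=\pi(u)+u''$. Applying $\varepsilon$ gives $\varepsilon(u'')=0$, hence $u''=0$. Every simple comodule outside $D$ occurs in $u'$, so no arrow enters $D$ from outside. In particular, $W'\to W$ implies $W\to W'$. The class of $\Bbbk$ consists of the simple $A$-comodules, which proves (i).

By (i), the matrix of $\pi$ is block diagonal. Each block is idempotent and has strictly positive entries, so it has rank one by the Perron–Frobenius theorem. Its image is spanned by a vector with positive coefficients, which we normalize to obtain $u_j$. Since $e\in\mathcal E$ is supported in $D_1$, we get $u_1=e$. ∎

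We now introduce the provisional diagram
$$I=I(\Bbbk),\qquad d=\dim I.$$

**Lemma 2.3.** (i) *For $U\in D_1$ we have $I\otimes U\simeq I(U)\simeq U\otimes I$. In particular, $\chi_I$ commutes with $e$.*

(ii) *$\theta d\le n$.*

*Proof.* (i) Write $U=M^*$ with $M\in D_1$. The comodule $I\otimes U$ is injective, so it is determined by its socle. For simple $W$, (2.2) and (2.3) give
$$\dim\operatorname{Hom}(W,I\otimes U)=[W\otimes M:\Bbbk].$$
This vanishes if $W\notin D_1$, by Lemma 2.2. If $W\in D_1$, then $W\otimes M$ is an $A$-comodule and hence is semisimple. The multiplicity is then $\dim\operatorname{Hom}(W\otimes M,\Bbbk)=\dim\operatorname{Hom}(W,U)$. So the socle of $I\otimes U$ is $U$. The argument for $U\otimes I$ is symmetric.

(ii) Put $Q_j=\bigoplus_{W\in D_j}I(W)^{\oplus\dim W}$, so that $H\simeq Q_1\oplus\dots\oplus Q_\theta$. By (i),
$$\dim Q_1=d\sum_{U\in D_1}(\dim U)^2=d\dim A.$$
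Fix $j$ and $W\in D_j$. If $U\in D_1$, all composition factors of $U\otimes W$ lie in $D_j$. Hence
$$\operatorname{Hom}(U,Q_i\otimes W^*)\simeq\operatorname{Hom}(U\otimes W,Q_i)=0\qquad (i\ne j).$$
By (2.1), $Q_1^{\oplus\dim W}$ is a direct summand of $H\otimes W^*\simeq\bigoplus_i Q_i\otimes W^*$. None of its indecomposable summands occurs in $Q_i\otimes W^*$ for $i\neq j$. By the Krull–Schmidt theorem, it is a direct summand of $Q_j\otimes W^*$. Therefore $\dim Q_j\ge\dim Q_1$, and summing over $j$ gives $\dim H\ge\theta d\dim A$. ∎

## §3. Connected braided Hopf algebras of prime dimension

A braided Hopf algebra is *connected* if its coradical is $\Bbbk1$. The next result extends [AS, Proposition 7.5] from group algebras to all semisimple Hopf algebras.

**Proposition 3.1.** *Let $A$ be a semisimple Hopf algebra. A connected braided Hopf algebra $R$ of prime dimension $q$ in ${}^A_A\mathcal{YD}$ is a quantum line.*

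*Proof.* Suppose first that $R$ is coradically graded. Choose a simple Yetter–Drinfeld submodule $V$ of $R(1)=P(R)$. It generates the Nichols algebra $\mathfrak B(V)\subseteq R$. Applying [NZ] to the bosonizations, we see that $\dim\mathfrak B(V)$ divides $q$. Hence $R=\mathfrak B(V)$ and $R(1)=V$.

Put $B=R\#A$, and let $h(X)=\sum_i\dim R(i)\,X^i$. Let $m$ be the top degree of $R$, and let $e$ be the normalized integral of $A$. For every non-zero $z\in R(m)$, the element $\Lambda=ze$ is a non-zero right integral of $B$. So $\dim R(m)=1$ and $h$ is monic. We fix $z$ and $\Lambda$.

For $v\in V$, the formulas in $B$ are
$$\Delta(v)=v\otimes1+v_{(-1)}\otimes v_{(0)},\qquad \mathcal S(v)=-\mathcal S(v_{(-1)})v_{(0)},\qquad \mathcal S^2(v)=\mathcal S(v_{(-1)})\cdot v_{(0)}.$$
Thus $\mathcal S^2$ preserves $V$. It is a Hopf algebra automorphism of finite order and is the identity on $A$. By Schur's lemma, it acts on $V$ by a root of unity $\zeta$, and hence on $R(i)A$ by $\zeta^i$.

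For $t\in\Bbbk$, let $\phi_t$ be the Hopf algebra endomorphism of $B$ that multiplies $R(i)A$ by $t^i$. Then
$$\operatorname{tr}(\mathcal S^2\phi_t)=\dim A\cdot h(\zeta t). \tag{3.1}$$

**Claim 3.2.** *Every root of $h$ is a root of unity.*

We deform the adjoint action of $B$ by setting
$$b\triangleright_t y=b_{(1)}\,y\,\mathcal S(\phi_t(b_{(2)})).$$
This is again an action. We have $a\triangleright_t1=\varepsilon(a)$ for $a\in A$, and
$$v\triangleright_t y=vy-t\,(v_{(-1)}\cdot y)\,v_{(0)}\qquad(v\in V,\ y\in R).$$
At $t=1$ this is the braided adjoint action used in [AS].

Let $\beta_i=c_{V,V^{\otimes(i-1)}}\in\operatorname{End}V^{\otimes i}$ be the braiding, with $\beta_1=\operatorname{id}$. By induction, $(v_1\cdots v_i)\triangleright_t1$ is the image in $R(i)$ of $\Psi_i(v_1\otimes\dots\otimes v_i)$, where
$$\Psi_0=\operatorname{id},\qquad \Psi_i=(\operatorname{id}-t\beta_i)(\operatorname{id}_V\otimes\Psi_{i-1}).$$
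Products of this kind are familiar from factorizations of the quantum symmetrizer; see [DKKT].

The ribbon twist $\nu$ of ${}^A_A\mathcal{YD}$ has finite order [EG2]. The operator $\beta_i^{\,i}$ is the full twist on $i$ strands, so
$$\beta_i^{\,i}=\nu_{V^{\otimes i}}\,(\nu_V^{\otimes i})^{-1}.$$
The two factors commute, and so $\beta_i$ has finite order.

Suppose that $t$ is not a root of unity; the value $t=0$ is allowed. Then $\Psi_m$ is bijective, so $R(m)\triangleright_t1=R(m)$. Thus $z\triangleright_t1=\kappa_tz$ with $\kappa_t\neq0$. Let $\lambda\in B^*$ be the right integral with $\lambda(\Lambda)=1$. Lemma A.1 gives
$$\operatorname{tr}(\mathcal S^2\phi_t)=\lambda(\Lambda\triangleright_t1)=\lambda(z\triangleright_t1)=\kappa_t\,\lambda(z). \tag{3.2}$$
Comparing (3.1) and (3.2) at $t=0$ shows that $\lambda(z)\ne0$. Hence $h(\zeta t)\neq0$ whenever $t$ is not a root of unity. This proves Claim 3.2.

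**Claim 3.3.** *$\dim V=1$.*

By Claim 3.2, $h$ is a product of cyclotomic polynomials. Since $h(1)=q$, one of its factors is
$$\Phi_{q^j}(X)=\sum_{i=0}^{q-1}X^{iq^{j-1}}$$
for some $j\ge1$. Let $\bar h$ be the remainder of $h$ modulo $X^{q^j}-1$. Its coefficients are non-negative integers, and $\bar h=\Phi_{q^j}f$ with $\deg f<q^{j-1}$.

The coefficients of $f$ occur among those of $\bar h$, so they are non-negative integers. Also $f(1)=1$ and $f(0)\ge1$. Hence $f=1$ and $\bar h=\Phi_{q^j}$. The coefficient of $X$ in $\bar h$ is at least $\dim V$. Therefore $j=1$ and $\dim V=1$, which proves Claim 3.3.

It follows that $R=\Bbbk[v]/(v^q)$, where $V=\Bbbk v$, $\delta(v)=g\otimes v$ and $g\cdot v=\xi v$. The coefficient of $v\otimes v^{q-1}$ in $\Delta(v^q)=0$ is $1+\xi+\dots+\xi^{q-1}$. So $\xi$ has order $q$, and $R$ is a quantum line.

Now let $R$ be any connected braided Hopf algebra of dimension $q$. By the graded case, $\operatorname{gr}R$ is a quantum line. Hence $P(R)=\Bbbk y$, where $y$ generates $R$ and satisfies (1.1) with $n=q$. By the quantum binomial formula $y^q$ is primitive, so it is a multiple of $y$. But $g$ fixes $y^q$ and multiplies $y$ by $\xi\neq1$. Thus $y^q=0$. ∎

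## §4. Proof of Theorem 1.1

### 4.1 Sketch of the proof

We keep the notation of Section 2 and assume that the index $n=q$ is prime. By Lemma 2.3 (i), left multiplication by $\chi_I$ preserves both $eH$ and $\mathcal E$. On $eH$, which has dimension $q$, the traces of all its powers are divisible by $q$. This forces it to have a single eigenvalue modulo $q$, and so determines its trace on $\mathcal E$ modulo $q$.

Lemma 2.3 (ii) confines that trace to an interval of length less than $q$, so the congruence becomes an equality. The equality says that all composition factors of $I$ are $A$-comodules. We then identify the coradical and apply Proposition 3.1.

### 4.2 A congruence

**Lemma 4.1.** *Let $c\in K$ commute with $e$, and put $w=\varepsilon(c)$. The trace of left multiplication by $c$ on $\mathcal E$ is an integer congruent to $\theta w$ modulo $q$.*

*Proof.* By (2.4), the characteristic polynomial of $c$ on $eH$ has the form
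$$f(X)=X^q-\sigma_1X^{q-1}+\dots+(-1)^q\sigma_q.$$
Its roots are algebraic integers, because $K$ is a finitely generated $\mathbb Z$-module. By Lemma 2.1, their power sums satisfy
$$s_i=\operatorname{tr}L_{c^ie}=\frac{1}{\dim A}\operatorname{tr}L_{c^i\chi_A}\in q\mathbb Z\qquad(i\geq1).$$

Newton's identities read
$$i\sigma_i=\sum_{l=1}^i(-1)^{l-1}\sigma_{i-l}s_l,\qquad \sigma_0=1.$$
They show that the $\sigma_i$ are rational, and hence are integers. They also show that $q$ divides $\sigma_i$ for $1\le i<q$. Thus $f(X)\equiv X^q-b \pmod q$ for some $b\in\mathbb Z$.

By (2.1), the non-zero element $\chi_H$ belongs to $eH$ and satisfies $c\chi_H=w\chi_H$. So $f(w)=0$, and therefore
$$f(X)\equiv X^q-w^q\equiv(X-w)^q\pmod q. \tag{4.1}$$

The lattice $\mathcal L=\mathcal E\cap K$ has rank $\theta$ and is stable under left multiplication by $c$. Since $\mathcal L\subset eH$, the Cayley–Hamilton theorem gives $f(c)\mathcal L=0$. By (4.1), $c-w$ acts nilpotently on $\mathcal L/q\mathcal L$. Its trace on $\mathcal L$ is therefore divisible by $q$. ∎

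### 4.3 The coradical

Define the matrix $\mathbf m=(m_{ij})_{1\le i,j\le\theta}$ by
$$\chi_I\,u_j=\sum_i m_{ij}\,u_i. \tag{4.2}$$

**Lemma 4.2.** *The matrix $\mathbf m$ is $d$ times the identity. Consequently, every composition factor of $I$ is an $A$-comodule.*

*Proof.* The element $\chi_I-1$ is the character of $I/\Bbbk$. Hence $(\chi_I-1)u_j$ is a non-negative combination of simple characters. The $u_i$ have disjoint supports, so $m_{ij}\ge0$ and $m_{jj}\ge1$. Applying $\varepsilon$ to (4.2) gives $\sum_i m_{ij}=d$. Together with Lemma 2.3 (ii), this yields
$$0\le\theta d-\operatorname{tr}\mathbf m\le\theta d-\theta<q.$$

By Lemma 4.1, $\theta d-\operatorname{tr}\mathbf m$ is an integer divisible by $q$, so it is zero. Thus $m_{jj}=d$ for every $j$, and all other entries vanish.

In particular $\chi_Ie=de$. So all composition factors of $I\otimes A$, and hence those of its subcomodule $I$, lie in $D_1$. ∎

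**Proof of Theorem 1.1.** Consider the comodules whose composition factors all lie in $D_1$. This class is closed under subquotients, direct sums, tensor products and duals. Their matrix coefficients therefore span a Hopf subalgebra $A'$, with $A\subseteq A'\subseteq H$, whose simple comodules are exactly those in $D_1$. Since $[H:A]$ is prime, either $A'=A$ or $A'=H$.

Suppose that $A'=A$. By Lemma 4.2, $I$ is an $A'$-comodule, and so it is semisimple. As $I$ is indecomposable, $I=\Bbbk$. Every comodule $M\simeq M\otimes I$ is then injective. Thus $H$ is cosemisimple, and hence semisimple.

Suppose that $A'=H$. Every simple $H$-comodule is then an $A$-comodule, so $A$ is the coradical of $H$. The diagram of $H$ is a connected braided Hopf algebra of dimension $q$ in ${}^A_A\mathcal{YD}$. By Proposition 3.1, it is a quantum line.

The two cases exclude each other because $A\neq H$. In the second case $q$ divides $\dim A$, by (1.1). ∎

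**Remark 4.3.** Both hypotheses on $A$ are needed. There is a Hopf algebra of dimension 8 that is neither semisimple nor pointed, and its coradical has dimension 6 [St]. It contains the group algebra of $\mathbb Z/(2)$ with index 4, and Sweedler's Hopf algebra with index 2. Neither of these is its coradical.

## §5. Hopf algebras of dimension $pq$

To apply Theorem 1.1 we need a group-like element. The following lemma is known, see for instance [Ng3]; we include its short proof.

**Lemma 5.1.** *Suppose that $H$ is not semisimple and that $G(H)$ and $G(H^*)$ are trivial. Then 4 divides $\dim H$.*

*Proof.* We have $\mathcal S^4=\operatorname{id}$ and $\operatorname{tr}\mathcal S^2=0$. So the eigenspaces $H_+$ and $H_-$ of $\mathcal S^2$ have the same dimension.

Let $\lambda\in H^*$ be a non-zero right integral. The form $(x,y)\mapsto\lambda(xy)$ is non-degenerate. Since $G(H^*)$ is trivial, $H$ is unimodular, and so $\lambda(xy)=\lambda(\mathcal S^2(y)x)$ by [R2]. Taking $x=1$ gives $\lambda\circ\mathcal S^2=\lambda$. It follows that $H_+$ and $H_-$ are orthogonal, and that the form is non-degenerate and skew-symmetric on $H_-$. Hence $\dim H_-$ is even. ∎

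**Proof of Corollary 1.2.** Suppose that $H$ has dimension $pq$ and is not semisimple. Then $H^*$ is not semisimple either. Since 4 does not divide $pq$, Lemma 5.1 allows us to assume that $G(H)\neq1$, after replacing $H$ by $H^*$ if necessary.

The group $G(H)$ has a subgroup of prime order. This order divides $pq$, and we may call it $p$. The group algebra of this subgroup is a semisimple Hopf subalgebra of dimension $p$ and index $q$. Since $q$ does not divide $p$, Theorem 1.1 shows that $H$ is semisimple, a contradiction.

The last assertion now follows from the classification in the semisimple case [Ma], [GW], [EG1]. ∎

We also obtain restrictions when the dimension has three prime factors. For dimension $4p$, compare part (1) below with the main theorem of [CN].

**Corollary 5.2.** *Let $H$ be a non-semisimple Hopf algebra whose dimension is a product of three primes.*

1. *If $|G(H)|$ is composite, then $H$ is pointed and its diagram is a quantum line.*
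2. *If the three primes are distinct, then every proper Hopf subalgebra and every proper quotient Hopf algebra of $H$ has dimension 1 or a prime.*

*Proof.* In (1), $\Bbbk G(H)$ is a proper Hopf subalgebra of prime index, so Theorem 1.1 applies.

In (2), a proper Hopf subalgebra of composite dimension would be semisimple by Corollary 1.2. Its index would be a prime not dividing its dimension, so $H$ would be semisimple by Theorem 1.1. For quotients, apply the same argument to $H^*$. ∎

We do not settle whether every Hopf algebra of square-free dimension is semisimple. The congruence (4.1) uses that the index itself is prime.

## §6. Braided Hopf algebras of prime dimension

**Proof of Theorem 1.3.** The bosonization $H=R\#A$ contains $A$ with prime index $\dim R$. If $H$ is not semisimple, then $A$ is its coradical by Theorem 1.1.

The map $\operatorname{id}\otimes\varepsilon:H\to R$ is a surjection of coalgebras. The coradical of $R$ is therefore contained in the image of the coradical of $H$ [Mo, Corollary 5.3.5], and that image is $\Bbbk1$. So $R$ is connected, and Proposition 3.1 shows that it is a quantum line. ∎

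## Appendix. A trace formula

We recall the form of Radford's trace formula [R2] used in Section 3. Let $B$ be a Hopf algebra and $\Lambda\in B$ a right integral. Let $\lambda\in B^*$ satisfy $\lambda(b_{(1)})b_{(2)}=\lambda(b)1$ for all $b\in B$, and $\lambda(\Lambda)=1$.

**Lemma A.1.** *For every Hopf algebra endomorphism $\phi$ of $B$,*
$$\operatorname{tr}(\mathcal S^2\phi)=\lambda\big(\Lambda_{(1)}\,\mathcal S(\phi(\Lambda_{(2)}))\big).$$

*Proof.* For $b\in B$,
$$\Lambda_{(1)}b\otimes\Lambda_{(2)}=\Delta(\Lambda b_{(1)})\,(1\otimes\mathcal S(b_{(2)}))=\Lambda_{(1)}\otimes\Lambda_{(2)}\mathcal S(b).$$
Applying $\lambda\otimes\mathcal S^{-1}$ gives $b=\lambda(\Lambda_{(1)}b)\,\mathcal S^{-1}(\Lambda_{(2)})$. Hence
$$\operatorname{tr}F=\lambda\big(\Lambda_{(1)}F(\mathcal S^{-1}(\Lambda_{(2)}))\big)$$
for every linear endomorphism $F$ of $B$. Take $F=\mathcal S^2\phi$, and use that $\phi$ commutes with $\mathcal S$. ∎
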